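\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}

\newtheorem{introthm}{Theorem}
\newtheorem*{jordan}{Jordan's theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

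\title[The Jordan property via termination of adjunction]
{The Jordan property for local fundamental groups via termination of adjunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the regional fundamental group of an
$n$-dimensional klt singularity has a normal abelian subgroup of rank at
most $n$ whose index is bounded in terms of $n$.
Boundedness of Fano varieties is replaced by an argument with adjoint linear
systems and osculating spaces, and the bound is explicit.
The argument also reproves the Jordan property of the Cremona groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Varieties are irreducible and defined over $\cc$, and a \emph{singularity} is
the germ of an algebraic pair at a closed point.
A group has \emph{rank} at most $r$ if it can be generated by $r$ elements.

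Two groups describe the topology near a singularity $x\in(X,\Delta)$.
The local fundamental group $\pi_1^{\rm loc}(X,x)$ is that of a small
punctured neighborhood of $x$.
The regional fundamental group $\pi_1^{\rm reg}(X,\Delta,x)$ is the orbifold
fundamental group of the smooth part of a small neighborhood, see
Definition~\ref{def:reg}.
For klt singularities, Xu,~\cite{Xu14}, proved that the first group has finite
profinite completion.
Braun then obtained the following.

\begin{introthm}[{\cite[Theorem~1]{Bra21}}]\label{thm:braun}
The group $\pi_1^{\rm reg}(X,\Delta,x)$ is finite for every klt singularity
$x\in(X,\Delta)$.
\end{introthm}

Starting from this result, Braun, Filipazzi, Moraga, and
Svaldi,~\cite[Theorem~2]{BFMS22}, showed that these groups are uniformly
close to being abelian.
The purpose of this paper is to give a simpler proof of their theorem.

\begin{introthm}\label{thm:main}
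For each $n\geq 1$ there is an integer $c(n)$ such that every
$n$-dimensional klt singularity $x\in(X,\Delta)$ admits an exact sequence
\[
1\longrightarrow A\longrightarrow \pi_1^{\rm reg}(X,\Delta,x)
\longrightarrow N\longrightarrow 1
\]
with $A$ finite abelian of rank at most $n$ and $|N|\leq c(n)$.
The same holds for every quotient of $\pi_1^{\rm reg}(X,\Delta,x)$, in
particular for $\pi_1^{\rm loc}(X,x)$ when $n\geq 2$.
\end{introthm}

The condition $n\geq2$ in the last clause is implicit in~\cite{BFMS22}, since
a punctured disk has fundamental group $\zz$.
A value for $c(n)$ is given in~\eqref{eq:c}.

\subsection*{The Jordan property}
The model for Theorem~\ref{thm:main} is the linear case,~\cite{Jor78}.

\begin{jordan}
For each $s$ there is an integer $a(s)$ such that every finite subgroup of
${\rm GL}_s(\cc)$ has a normal abelian subgroup of index at most $a(s)$.
\end{jordan}

The proof in~\cite{BFMS22} takes a plt blow-up of the singularity and analyzes
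a neighborhood of the exceptional divisor by means of Whitney stratifications.
Moraga,~\cite{Mor21}, gave a second proof, with a sharper bound on the rank,
by studying finite group actions on the universal cover.
Both rest on a theorem of Prokhorov and Shramov,~\cite[Theorem~4.2]{PS16}:
a finite group acting on a rationally connected projective variety has a
subgroup that fixes a point and whose index is bounded in terms of the
dimension.
Granting that theorem, one can finish in a few lines, see
Remark~\ref{rem:PS}.
So this is where the difficulty lies.
Its proof needs the equivariant minimal model program and the boundedness of
terminal Fano varieties, due to Birkar,~\cite{Bir19,Bir21}.

We use neither the fixed point theorem nor boundedness.
Instead, we prove the following global statement directly.

\begin{introthm}\label{thm:bundle}
For all $d,r\geq0$ there is an integer $J(d,r)$ with the following property.
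If a finite group acts faithfully on a vector bundle of rank at most $r$ over
a smooth projective rationally connected variety of dimension at most $d$,
then it has an abelian subgroup of rank at most $d+r$ and index at most
$J(d,r)$.
\end{introthm}

The idea is as follows.
Let $G$ act on a rationally connected variety $Z$.
Take an invariant very ample divisor and add $K_Z$ to it for as long as the
linear system stays birational.
For the last birational system, an osculating space of bounded order at a
very general point must contain a curve through that point.
Otherwise, Kawamata--Viehweg vanishing would allow one more step.
This produces an equivariant map to a variety of smaller dimension, carrying a
vector bundle of bounded rank on which $G$ acts faithfully.
By induction we may assume that the group acting on the base of a bundle is
abelian, and that case follows from Riemann--Roch and Jordan's theorem.
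Neither the number of adjunction steps nor the degree of any variety has to be
bounded.

A finite group of birational self-maps acts biregularly on some smooth
projective model.
Hence, the case $r=0$ of Theorem~\ref{thm:bundle} recovers the Jordan property
for Cremona groups,~\cite[Theorem~1.8]{PS16}, with an explicit constant and
without the minimal model program.
The case $r=1$ gives Theorem~\ref{thm:main}.
This last deduction uses three results that are also inputs
of~\cite{BFMS22}: the existence of plt blow-ups, the rational connectedness of
log Fano varieties, and Theorem~\ref{thm:braun}.
The latter serves only to know that the group is finite; the bounds on rank
and index are proved for all finite quotients without it.

\subsection*{Earlier ideas}
Termination of adjunction goes back to Castelnuovo and Enriques, and successive
adjoints appear in the classical work of Kantor and Wiman on finite groups of
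plane Cremona transformations; see~\cite{DI09} for the history.
Lemma~\ref{lem:adjoint} is a form of Demailly's criterion in terms of Seshadri
constants,~\cite{Dem92}.
Lemma~\ref{lem:triangle} is a variant of the differentiation lemma of Ein,
K\"uchle, and Lazarsfeld,~\cite[Proposition~2.3]{EKL95}.
The principle that small Seshadri constants force fibrations was developed by
Nakamaye and by Hwang and Keum,~\cite{HK03}; see also~\cite{AI20}.
Lemma~\ref{lem:orbits} and its proof by invariant cycles are essentially due to
Haution,~\cite{Hau19}, and Koll\'ar--Zhuang,~\cite{KZ24}.
J.~Xu,~\cite{Xu20}, applied such results to $p$-subgroups of Cremona groups.
Pulling back a plt blow-up to a finite cover is the method of~\cite{Xu14}, and
is also used in~\cite[\S6]{BFMS22}.
To our knowledge, Proposition~\ref{prop:descent} and the induction on vector
bundles built on it are new.

\subsection*{Structure of the paper}
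The results that we quote are listed in \S\ref{sec:prelim}.
The step that lowers the dimension is carried out in \S\ref{sec:osc}, and
Theorem~\ref{thm:bundle} is proved in \S\ref{sec:global}.
Theorem~\ref{thm:main} follows in \S\ref{sec:proof}.
Two examples and a question make up \S\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

This section fixes the definitions and states the standard facts used later.
Boundaries are effective $\qq$-divisors, and klt and plt pairs are as
in~\cite{KM98}.

\begin{definition}\label{def:reg}
Let $x\in(X,\Delta)$ be a klt singularity.
For a component $P$ of $\Delta$ with coefficient $a_P$, let $n_P$ be the
largest positive integer with $1-\frac1{n_P}\leq a_P$.
Let $U$ be the intersection of $X$ with a small open ball centered at $x$, and
put $U^\circ=U\setminus(\Sing X\cup\Supp\Delta)$.
Then $\pi_1^{\rm reg}(X,\Delta,x)$ is the quotient of $\pi_1(U^\circ)$ by the
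relations $\gamma^{n_P}=1$, where $\gamma$ is a small loop around a branch of
$P$.
We also set $\pi_1^{\rm loc}(X,x)=\pi_1(U\setminus\{x\})$.
Shrinking the ball induces isomorphisms on these groups.
\end{definition}

The complement of a proper analytic subset in a connected normal space is
connected, and its fundamental group surjects onto that of the space.
So, in dimension at least two, $\pi_1^{\rm loc}(X,x)$ is a quotient of
$\pi_1^{\rm reg}(X,\Delta,x)$.

\begin{definition}
Let $G$ be a finite group acting on a variety $Z$.
A \emph{faithful $G$-bundle} on $Z$ is a $G$-equivariant vector bundle such
that $G$ acts faithfully on its total space.
The action on $Z$ itself may have a kernel.
A linear system is \emph{birational} if it defines a map that is birational
onto its image.
\end{definition}

We use equivariant resolution of singularities,~\cite{BM97}, the
Hirzebruch--Riemann--Roch theorem, and the following facts.

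\begin{enumerate}
\item[(F1)] (Cartan's lemma.) If a finite group acts faithfully and
holomorphically on a connected complex manifold and fixes a point, then it
acts faithfully on the tangent space at that point.

\item[(F2)] (Kawamata--Viehweg vanishing.) If $D$ is a nef and big divisor on a
smooth projective variety $W$, then $H^1(W,K_W+D)=0$,
see~\cite[Theorem~2.64]{KM98}.

\item[(F3)] Rational connectedness of projective varieties is preserved by
dominant rational maps.
A smooth projective rationally connected variety $Z$ has $\chi(\OO_Z)=1$.
If $\dim Z>0$, it has a covering family of curves $C$ with $K_Z\cdot C<0$.
See~\cite[Chapter~4]{Deb01}.

\item[(F4)] A klt singularity $x\in(X,\Delta)$ of dimension at least two has a
\emph{plt blow-up},~\cite[Lemma~1]{Xu14}.
This is a projective birational morphism $\pi\colon Y\to X$, an isomorphism
over $X\setminus\{x\}$, such that $E=\pi^{-1}(x)$ is a prime divisor, the pair
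$(Y,\Delta_Y+E)$ is plt, and $-(K_Y+\Delta_Y+E)$ is $\pi$-ample.
Here $\Delta_Y$ is the strict transform of $\Delta$.

\item[(F5)] If $(Y,B)$ is plt, $\rho\colon Y'\to Y$ is finite and surjective
with $Y'$ normal, and $K_{Y'}+B'=\rho^*(K_Y+B)$ with $B'\geq0$, then $(Y',B')$
is plt,~\cite[Proposition~5.20]{KM98}.
For a plt pair $(Y,B)$, the divisor $\lfloor B\rfloor$ is normal and adjunction
gives a klt pair on it, see~\cite[Proposition~5.51]{KM98}
and~\cite[Chapters~16--17]{Kol92}.
These statements hold for analytic spaces with the same proofs; the relative
vanishing theorem that they require is in~\cite[\S3]{Nak87}.

\item[(F6)] If $(E,\Delta_E)$ is a projective klt pair with $-(K_E+\Delta_E)$
ample, then $E$ is rationally connected,~\cite[Theorem~1]{Zha06}.
\end{enumerate}

Facts (F4)--(F6) are needed only in \S\ref{sec:proof}.

\section{Adjoint systems and osculating spaces}\label{sec:osc}

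The aim of this section is to trade an action on a rationally connected
variety for an action on a vector bundle of bounded rank over a smaller one.
Put
\[
R(d)=\binom{2^dd+d}{d}.
\]

\begin{proposition}\label{prop:descent}
Let $G$ be a finite group acting faithfully on a smooth projective rationally
connected variety $Z$ of dimension $d\geq1$.
Then there is a faithful $G$-bundle of rank at most $R(d)$ on a smooth
projective rationally connected variety of dimension less than $d$.
\end{proposition}

We prepare the proof with three lemmas on a projective variety
$S\subset\pp^M$ of dimension $d\geq1$.
Fix a countable algebraically closed field $k\subset\cc$ over which $S$ is
defined.
Call a point $x\in S(\cc)$ \emph{generic} if it lies in no proper closed subset
of $S$ defined over $k$.
Such a point is smooth, and evaluation at it identifies $k(S)$ with a subfield
$k(x)\subset\cc$.
The group $\Aut(\cc/k)$ permutes the generic points transitively, and the
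stabilizer of $x$ has fixed field $k(x)$.
If a subvariety $F\subset S$ contains a generic point of $S$, then such points
are Zariski dense in $F$, because $F$ is not a countable union of proper closed
subsets.

\begin{definition}
Let $x\in S$ be a smooth point, and let $f$ be a lift of the embedding to
$\cc^{M+1}\setminus\{0\}$ near $x$.
The \emph{osculating space} $T^i_x\subset\cc^{M+1}$ is the span of the partial
derivatives $\partial^\alpha f(x)$ with $|\alpha|\leq i$, in any local
coordinates.
We set
\[
S_i(x)=S\cap\pp(T^i_x),
\]
viewed as a closed subset of $S$.
\end{definition}

A linear form vanishes on $T_x^i$ exactly when its restriction to $S$ vanishes
to order at least $i+1$ at $x$.
Also, $\dim T^i_x\leq\binom{i+d}{d}$.
The construction commutes with $\Aut(\cc/k)$, so the local dimension
\[
\delta(i)=\dim_xS_i(x)
\]
is the same for all generic $x$.
It is a non-decreasing function of $i$.

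\begin{lemma}\label{lem:adjoint}
Let $L$ be a divisor on a smooth projective variety $Z$ such that $|L|$ maps
$Z$ birationally onto $S\subset\pp^M$.
If $\delta(2d)=0$, then $|K_Z+L|$ is birational.
\end{lemma}

\begin{proof}
Resolve the map by birational morphisms $p\colon W\to Z$ and $q\colon W\to S$,
with $W$ smooth and projective.
The pull-back $H$ of the hyperplane class is nef and big, and $p^*L-H$ is
linearly equivalent to an effective divisor.
Thus
\[
H^0(W,K_W+H)\subset H^0(W,K_W+p^*L)=H^0(Z,K_Z+L),
\]
and it is enough to show that $|K_W+H|$ is birational.

Let $\Omega\subset W$ be the set of points at which $q$ is a local isomorphism
and whose image is generic.
Let $C\subset W$ be an irreducible curve through a point $x\in\Omega$.
Since $\delta(2d)=0$, the curve $q(C)$ does not lie in $S_{2d}(q(x))$.
So some member of $|H|$ has multiplicity at least $2d+1$ at $x$ and does not
contain $C$.
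Therefore
\begin{equation}\label{eq:seshadri}
H\cdot C\geq(2d+1)\mult_xC.
\end{equation}

Let $\sigma\colon W'\to W$ be the blow-up of two distinct points
$x,y\in\Omega$, with exceptional divisors $E_x$ and $E_y$.
By~\eqref{eq:seshadri}, the divisors $D_x=\sigma^*H-(2d+1)E_x$ and
$D_y=\sigma^*H-(2d+1)E_y$ are nef.
Hence
\[
D=\sigma^*H-dE_x-dE_y=\tfrac1{2d+1}\left(dD_x+dD_y+\sigma^*H\right)
\]
is nef and big.
We have $K_{W'}+D=\sigma^*(K_W+H)-E_x-E_y$, so (F2) shows that $|K_W+H|$
separates $x$ and $y$.
The associated map is thus injective on $\Omega$.
As $\Omega$ is the complement of countably many proper closed subsets, the map
is birational onto its image.
\end{proof}

The sets $S_i(x)$ satisfy a triangle inequality.

\begin{lemma}\label{lem:triangle}
If $x$ and $y$ are generic and $y\in S_i(x)$, then
$S_j(y)\subset S_{i+j}(x)$ for all $j\geq0$.
\end{lemma}

\begin{proof}
The $k$-linear derivations $\theta\colon\cc\to\cc$ act on $\cc^{M+1}$
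coordinatewise.
For a subspace $T\subset\cc^{M+1}$, let $T^+$ be the complex span of $T$ and
all the sets $\theta(T)$.
We claim that
\begin{equation}\label{eq:plus}
(T^m_z)^+=T^{m+1}_z
\end{equation}
for every generic point $z$ and every $m\geq0$.

Choose a transcendence basis $t_1,\dots,t_d$ of $k(S)$ over $k$, and a lift $f$
with entries in $k(S)$.
Since $z$ is generic, the $t_l$ give local coordinates at $z$.
For $h\in k(S)$ we have the chain rule
\[
\theta(h(z))=\sum_{l=1}^d\theta(t_l(z))\,\frac{\partial h}{\partial t_l}(z),
\]
because both sides are $k$-derivations $k(S)\to\cc$ that agree on the $t_l$.
Applied to the entries of $\partial^\alpha f$, this and the Leibniz rule give
$(T^m_z)^+\subset T^{m+1}_z$.
The numbers $t_l(z)$ are algebraically independent over $k$, so the values
$\theta(t_l(z))$ can be prescribed at will.
This gives the other inclusion in~\eqref{eq:plus}.

By hypothesis $T^0_y\subset T^i_x$.
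The operation $T\mapsto T^+$ preserves inclusions, and applying it $j$ times
yields $T^j_y\subset T^{i+j}_x$.
\end{proof}

\begin{lemma}\label{lem:leaves}
Assume that $\delta(i)=\delta(2i)$.
Then, for every generic $x$, exactly one irreducible component $F_x$ of
$S_i(x)$ passes through $x$.
Moreover, the generic points $y\in F_x$ with $F_y=F_x$ are dense in $F_x$.
\end{lemma}

\begin{proof}
Let $F$ be a component of $S_i(x)$ through $x$ of dimension $\delta(i)$.
Since $\delta(i)=\delta(2i)$, it is also a component of $S_{2i}(x)$.
The generic points $y\in F$ that lie on no other component of $S_{2i}(x)$ are
dense in $F$.
For such a point, Lemma~\ref{lem:triangle} gives $S_i(y)\subset S_{2i}(x)$, so
every component of $S_i(y)$ through $y$ lies in $F$.
One of these components has dimension $\delta(i)=\dim F$.
Hence $F$ is the only component of $S_i(y)$ through $y$.
Conjugating by $\Aut(\cc/k)$, we get uniqueness at every generic point, and
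then $F_x=F=F_y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Take a $G$-linearized very ample line bundle $L_0$ on $Z$, for instance the
tensor product of the $G$-translates of a very ample line bundle.
For large $m$, the bundle $L_0+mK_Z$ is negative on the covering family in
(F3), so it has no sections.
Let $m\geq0$ be the largest integer for which $|L_0+mK_Z|$ is birational, and
put $L=L_0+mK_Z$.

The bundle $L$ is $G$-linearized.
So $G$ acts linearly on $H^0(Z,L)^\vee=\cc^{M+1}$, and it acts faithfully on
the image $S\subset\pp^M$ of $Z$.
Choose $k$ so that it also contains the matrix entries of the elements of $G$.
Then $G$ preserves the set of generic points.

Since $|K_Z+L|$ is not birational, Lemma~\ref{lem:adjoint} gives
\[
1\leq\delta(2d)\leq\delta(4d)\leq\dots\leq\delta(2^{d+1}d)\leq d.
\]
There are $d+1$ values of $\delta$ in this chain, so $\delta(i)=\delta(2i)\geq1$
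for some $i\leq2^dd$.
For generic $x$, let $F_x$ be as in Lemma~\ref{lem:leaves}, and let
$V_x\subset T^i_x$ be the span of the cone over $F_x$.
We have $V_{gx}=gV_x$, both for $g\in G$ and for $g\in\Aut(\cc/k)$.
In particular, $r=\dim V_x$ does not depend on $x$, and $r\leq R(d)$.

Fix a generic point $x$.
The point $V_x$ of the Grassmannian is fixed by $\Aut(\cc/k(x))$, so it is
defined over $k(x)\simeq k(S)$.
It therefore determines a rational map
\[
\phi\colon S\dashrightarrow{\rm Gr}(r,\cc^{M+1})
\]
defined over $k$.
By conjugation, $\phi(y)=V_y$ for all generic $y$, so $\phi$ is
$G$-equivariant.
By Lemma~\ref{lem:leaves}, it is constant on the positive-dimensional variety
$F_x$.
If $\phi$ were generically finite, it would be quasi-finite on a non-empty open
set defined over $k$, hence at $x$.
So the closure of the image of $\phi$ has dimension less than $d$.

Let $Z'$ be an equivariant projective resolution of this closure.
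It is rationally connected by (F3).
Let $\VV\subset Z'\times\cc^{M+1}$ be the pull-back of the tautological
bundle.
The projection $\VV\to\cc^{M+1}$ is equivariant, and its image contains the
line over each generic point of $S$.
An element of $G$ acting trivially on $\VV$ thus acts trivially on $S$, and is
the identity.
\end{proof}

\section{Jordan property of equivariant vector bundles}\label{sec:global}

Here we prove Theorem~\ref{thm:bundle}, starting with the case where the group
acting on the base is abelian.
Let $\mu(s)$ be the least common denominator of the coefficients of the Todd
polynomials of degree at most $s$.
With $a(s)$ as in Jordan's theorem, put
\[
b(s)=\mu(s)\cdot\bigl(a(s)!\bigr)^{s+1}.
\]

\begin{lemma}[cf.~\cite{Hau19,KZ24}]\label{lem:orbits}
Let a finite abelian group $\Gamma$ act on a smooth projective variety $Z$ with
$\dim Z\leq s$ and $\chi(\OO_Z)=1$.
Then the greatest common divisor of the lengths of the orbits divides $\mu(s)$.
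\end{lemma}

\begin{proof}
We may assume that $d=\dim Z>0$.
On a $\Gamma$-variety, call a Chow class \emph{good} if it is represented by a
$\Gamma$-invariant cycle.

If $L$ is a linearized line bundle and $\alpha$ is good, then
$c_1(L)\cap\alpha$ is good.
To see this, we may take $\alpha$ to be the sum of the distinct translates of a
subvariety $W$.
The stabilizer $\Gamma_W$ is finite and abelian, so it has an eigenvector in
the complex vector space of rational sections of $L|_W$.
The divisor of this section is $\Gamma_W$-invariant.
The sum of its translates over $\Gamma/\Gamma_W$ is an invariant cycle
representing $c_1(L)\cap\alpha$.

Apply this to $\OO(1)$ on the projectivized tangent bundle
$p\colon\pp(T_Z)\to Z$.
It shows that the Segre classes
\[
s_i(T_Z)\cap\alpha=p_*\bigl(c_1(\OO(1))^{d-1+i}\cap p^*\alpha\bigr)
\]
take good classes to good classes.
So do the Chern classes of $T_Z$, which are integer polynomials in the Segre
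classes,~\cite[\S\S3.1--3.2]{Ful98}.
By Hirzebruch--Riemann--Roch, $\mu(s)=\mu(s)\chi(\OO_Z)$ is then the degree of
an invariant zero-cycle.
Such a degree is an integer combination of orbit lengths.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $\VV$ be a faithful $G$-bundle on a smooth projective variety $Z$ with
$\chi(\OO_Z)=1$ and $\dim Z+\rank\VV\leq s$.
If the image of $G$ in $\Aut(Z)$ is abelian, then $G$ has an abelian subgroup
of rank at most $s$ whose index divides $b(s)$.
\end{proposition}

\begin{proof}
Let $z\in Z$.
The stabilizer $G_z$ contains the commutator subgroup of $G$, so it is normal.
It fixes the point $(z,0)$ of the total space of $\VV$, so it embeds in
${\rm GL}_s(\cc)$ by (F1).
By Jordan's theorem, $G_z$ has a normal abelian subgroup $B$ of index
$e\leq a(s)$.
Being diagonalizable, $B$ has rank at most $s$.
Let $B_z$ be the subgroup generated by the $e$-th powers of the elements of
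$G_z$.
It is characteristic in $G_z$, hence normal in $G$.
From $B^e\subset B_z\subset B$ we see that $B_z$ is abelian of rank at most
$s$, and that $[G_z:B_z]$ divides $e^{s+1}$.

Let $p$ be a prime dividing $|G|$, and let $v_p$ be the $p$-adic valuation.
By Lemma~\ref{lem:orbits}, there is a point $z$, depending on $p$, with
$v_p([G:G_z])\leq v_p(\mu(s))$.
Let $A_p$ be the Sylow $p$-subgroup of the corresponding $B_z$.
It is normal in $G$, and
\[
v_p([G:A_p])=v_p([G:B_z])\leq v_p(b(s)).
\]
Normal subgroups of coprime orders commute.
Hence the $A_p$ generate their direct product, which is abelian of rank at most
$s$ and has index dividing $b(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Define $J(0,r)=b(r)$ and $J(d,r)=b(d+r)\,J(d-1,R(d))$ for $d\geq1$.
We argue by induction on $d$, for all $r$ at once.
Let $\VV$ be a faithful $G$-bundle on $Z$ as in the statement, and let
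$\overline G$ be the image of $G$ in $\Aut(Z)$.
Recall from (F3) that $\chi(\OO_Z)=1$.

If $Z$ is a point, Proposition~\ref{prop:abelian} applies directly.
Otherwise, Proposition~\ref{prop:descent} provides a faithful
$\overline G$-bundle of rank at most $R(d)$ on a smooth projective rationally
connected variety of dimension at most $d-1$.
By induction, $\overline G$ has an abelian subgroup of index at most
$J(d-1,R(d))$.
Now apply Proposition~\ref{prop:abelian}, with $s=d+r$, to the preimage of this
subgroup in $G$ and to the bundle $\VV$.
\end{proof}

\section{Proof of the Jordan property}\label{sec:proof}

It remains to attach a faithful line bundle to a klt singularity.
We use the normal bundle of an exceptional divisor on a finite cover.

\begin{proposition}\label{prop:local}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $n\geq2$, and let $G$ be
a finite quotient of $\pi_1^{\rm reg}(X,\Delta,x)$.
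Then there is a faithful $G$-bundle of rank one on a smooth projective
rationally connected variety of dimension $n-1$.
\end{proposition}

\begin{proof}
Take $U$ and $U^\circ$ as in Definition~\ref{def:reg}.
We may assume that $x\notin U^\circ$, since otherwise $G$ is trivial.
Let $\pi\colon Y\to U$ be the restriction of a plt blow-up as in (F4), with
exceptional divisor $E$.
Then $U^\circ$ is the complement of a proper analytic subset of $Y$.
By the Grauert--Remmert extension theorem,~\cite{GR58}, the connected
$G$-cover of $U^\circ$ extends to a finite map $\rho\colon Y'\to Y$.
Here $Y'$ is a connected normal analytic space on which $G$ acts faithfully.
Let $E'=\rho^{-1}(E)$, with its reduced structure.
It is $G$-invariant, and it is projective because it is finite over $E$.

The space $E'$ is connected.
Indeed, the $G$-cover of $U^\circ$ remains connected when the ball shrinks.
So the preimages in $Y'$ of the smaller balls are connected.
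As $\pi\circ\rho$ is proper, they form a basis of neighborhoods of the compact
set $E'$.

In codimension one, $\rho$ ramifies only over $E$ and $\Delta_Y$.
The ramification formula gives
\[
K_{Y'}+\Delta'+E'=\rho^*(K_Y+\Delta_Y+E),
\]
where a divisor with ramification index $e$ over a component $P$ of $\Delta_Y$
has coefficient $1-e(1-a_P)$ in $\Delta'$.
Since $e$ divides $n_P$ and $n_P(1-a_P)\leq1$, we have $\Delta'\geq0$.
By (F5), the pair $(Y',\Delta'+E')$ is plt and $E'$ is normal, hence
irreducible.
Adjunction gives a klt pair $(E',\Delta_{E'})$.
The divisor $-(K_{E'}+\Delta_{E'})$ is ample, being the pull-back of
$-(K_Y+\Delta_Y+E)|_E$ by a finite map.
By (F6), $E'$ is rationally connected.

After shrinking $U$, take a $G$-equivariant projective resolution $W\to Y'$ on
which the strict transform $Z$ of $E'$ is smooth.
Then $Z$ is projective and rationally connected.
Its normal bundle in $W$ is a $G$-equivariant line bundle, algebraic by GAGA.
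Suppose that $g\in G$ acts trivially on this bundle.
Then $g$ fixes each point $z\in Z$ and acts trivially on both $T_zZ$ and
$T_zW/T_zZ$.
As $g$ has finite order, it acts trivially on $T_zW$.
By (F1), $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G=\pi_1^{\rm reg}(X,\Delta,x)$ is finite by
Theorem~\ref{thm:braun}.
If $n=1$, it is cyclic and we take $A=G$.
If $n\geq2$, Proposition~\ref{prop:local} and Theorem~\ref{thm:bundle} give an
abelian subgroup of rank at most $(n-1)+1=n$ and index at most $J(n-1,1)$.
The intersection $A$ of its conjugates is normal in $G$ and abelian of rank at
most $n$.
Its index is at most
\begin{equation}\label{eq:c}
c(n)=J(n-1,1)!=\Bigl(b(n)\prod_{d=1}^{n-1}b\bigl(d-1+R(d)\bigr)\Bigr)!\,.
\end{equation}
In any quotient of $G$, the image of $A$ is a normal abelian subgroup
satisfying the same bounds.
\end{proof}

\begin{remark}\label{rem:PS}
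If one grants~\cite[Theorem~4.2]{PS16}, then a subgroup of bounded index in $G$
fixes a point of the variety in Proposition~\ref{prop:local}.
That subgroup embeds in ${\rm GL}_n(\cc)$, and Jordan's theorem applies.
The arguments of \S\ref{sec:osc} and \S\ref{sec:global} replace this citation,
together with the results of~\cite{Bir19,Bir21} on which it depends.
\end{remark}

\section{Examples and questions}\label{sec:ex}

The two examples below illustrate the two halves of the induction.

\begin{example}
The last birational adjoint system can have arbitrarily large dimension, so it
is not enough to apply Jordan's theorem to its space of sections.
Take $Z=\pp^1\times\pp^1$ and $L=\OO(1,m)$ with $m\geq9$.
Then $L$ is very ample, $|K_Z+L|$ is empty, and $h^0(Z,L)=2m+2$.
Both $S_4(x)$ and $S_8(x)$ are the line of the scroll $S$ through $x$.
The proof of Proposition~\ref{prop:descent} yields a bundle of rank two on
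$\pp^1$, for every such $m$.
\end{example}

\begin{example}
Proposition~\ref{prop:abelian} fails when $\chi(\OO_Z)=0$.
The Heisenberg group of order $m^3$ acts faithfully on a line bundle of degree
$m$ over an elliptic curve.
It acts on the curve by translations, yet each of its abelian subgroups has
index at least $m$.
\end{example}

The points chosen in the proof of Proposition~\ref{prop:abelian} vary with the
prime $p$.
For this reason, our argument does not reprove the fixed point theorem of
Prokhorov and Shramov.

\begin{question}
Can one show, without boundedness of Fano varieties, that a finite abelian
group acting on a smooth projective rationally connected variety has a subgroup
that fixes a point and whose index is bounded in terms of the dimension?
By Theorem~\ref{thm:bundle}, the same statement for all finite groups would
follow.
\end{question}

\end{document}
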